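# Explicit Capacity-Achieving Non-Malleable Codes in the Split-State Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct explicit non-malleable codes of optimal rate against split-state tampering. For any constant number $s\ge2$ of states, each of $n$ bits, we obtain:

(1) Codes of rate $1-1/s-\delta$ and error $2^{-\Omega(\delta^3n)}$, for every constant $\delta>0$. This matches the capacity $1-1/s$ found by Cheraghchi and Guruswami [CG14a]. For two states the rate approaches $1/2$, where Li [Li17] achieved $\Omega(1/\log n)$ and the best previous explicit code achieved $1/3$ [AKOOS22].

(2) Codes of error $\varepsilon$ and message length $(s-1)n-O(\log^3(1/\varepsilon)\log n)$. In particular, a $k$-bit message can be encoded with negligible error into two states of $k+\mathrm{polylog}(k)$ bits each.

The results extend to states of unequal lengths, and the codes are super-strongly non-malleable. The main new tool is a two-source condenser whose guarantee is certified by a small combination of rectangles.

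## 1 Introduction

Non-malleable codes were defined by Dziembowski, Pietrzak and Wichs [DPW10] for settings where an adversary is too powerful for errors to be corrected or even detected. The adversary may preserve the message or destroy it, but should be unable to turn it into a related message. In the *split-state model*, the codeword is stored in several parts and each part is tampered with separately by an arbitrary function.

A *code with state lengths $n_1,\dots,n_s$* consists of a randomized map $\mathsf{Enc}:\{0,1\}^k\to\prod_j\{0,1\}^{n_j}$ and a deterministic map $\mathsf{Dec}$ with values in $\{0,1\}^k\cup\{\bot\}$, such that $\mathsf{Dec}(\mathsf{Enc}(m))=m$ always. Its rate is $k/\sum_jn_j$. It is *explicit* if both maps run in polynomial time. A *split-state function* has the form $f(z_1,\dots,z_s)=(f_1(z_1),\dots,f_s(z_s))$.

**Definition 1.1.** A code is *non-malleable with error $\varepsilon$* if for every split-state $f$ there is a random function $G$, always either the identity or a constant, such that $\mathsf{Dec}(f(\mathsf{Enc}(m)))$ is $\varepsilon$-close to $G(m)$ for every $m$.

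We work with a stronger notion (see [FMNV14, AKO17]), in which a valid modified codeword is revealed in full.

**Definition 1.2.** Let $Z=\mathsf{Enc}(m)$ and $Z'=f(Z)$. Let $\mathsf{Tamper}_f(m)$ be $\mathsf{same}$ if $Z'=Z$, $\bot$ if $\mathsf{Dec}(Z')=\bot$, and $Z'$ otherwise. The code is *super-strongly non-malleable with error $\varepsilon$* if $\mathsf{Tamper}_f(m)$ and $\mathsf{Tamper}_f(\tilde m)$ are $\varepsilon$-close for all split-state $f$ and all $m,\tilde m$.

This implies Definition 1.1. Sample $\mathsf{Tamper}_f(0^k)$, and let $G$ be the identity if the outcome is $\mathsf{same}$ and the decoded constant otherwise.

**The capacity.** Cheraghchi and Guruswami [CG14a] showed that if the longest state is an $\alpha$ fraction of the codeword, then the best rate with vanishing error is $1-\alpha$. For $s$ equal states this is $1-1/s$. Their codes come from the probabilistic method and have message length $(s-1)n-O(\log(n/\varepsilon))$. In [CG14b] they asked for efficient two-state codes of rate approaching $1/2$.

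**Codes from non-malleable extractors.** The first explicit two-state codes handled one-bit messages [DKO13], and then longer messages at polynomially small rate [ADL14]. A reduction to seedless non-malleable extractors [CG14b] led to constant rate with ten states [CZ14] and to further two-state codes [CGL16]. Along this route Li reached rate $\Omega(1/\log n)$ with error $2^{-\Omega(n/\log n)}$ [Li17], then constant rate with constant error [Li19], and then a small constant rate with error $2^{-\Omega(n)}$ [Li23].

Low-error two-source extractors, including non-malleable ones, have recently improved greatly [DG26, Li26]. The reduction, however, multiplies the extractor's error by about $2^k$, so it gives high rate only when that error has a large exponent. We do not use these recent extractors.

**Codes of high rate.** Aggarwal and Obremski [AO20] gave the first two-state code with constant rate and negligible error. Kanukurthi, Obbattu and Sekar [KOS18] reached rate $1/3$ with three states, by protecting short keys non-malleably and using them to authenticate long strings. Aggarwal, Kanukurthi, Obbattu, Obremski and Sekar [AKOOS22] reached rate $1/3$ with two states and error $2^{-\Omega(k/\log^3k)}$. That work is the closest to ours, and to our knowledge its rate has not been improved.

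### 1.1 Our Results

**Theorem 1.3.** For every $s\ge2$ there is a constant $C$ with the following property. Let $n=n_1\ge\dots\ge n_s$, $n\ge2$ and $0<\varepsilon\le1/2$, and put
$$r=\min\left\{\log^3(1/\varepsilon)\log n,\ \ n^{2/3}\log^{1/3}(n/\varepsilon)\right\}.$$
For every positive integer $k\le n_2+\dots+n_s-Cr$ there is an explicit super-strongly non-malleable code with state lengths $n_1,\dots,n_s$, message length $k$ and error $\varepsilon$.

Thus capacity is achieved for every division of the codeword into a constant number of states. For equal states we get the following.

**Corollary 1.4.** Fix $s\ge2$. For all large $n$ there are explicit non-malleable codes with $s$ states of $n$ bits and any of these parameters:

1. rate $1-1/s-\delta$ and error $2^{-\Omega(\delta^3n)}$, for any constant $\delta>0$;
2. rate $1-1/s-O(\log^7n/n)$ and error $n^{-\log n}$;
3. rate $1-1/s-O(\log n/n)$ and any constant error.

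For constant error, the loss $O(r)$ matches that of the probabilistic construction up to a constant factor. For smaller error we do not reach its bound $O(\log(n/\varepsilon))$.

### 1.2 Overview of the Constructions and Techniques

Consider two states. We share the message between two strings $w_1,w_2$, each only slightly longer than the message. For every message, no rectangle can tell $(w_1,w_2)$ from a uniform pair. Each state also holds a short random string $A_j$, and $\mathsf{nmExt}(A_1,A_2)$ supplies authentication keys and a one-time pad, in the spirit of [KOS18, AKOOS22]. This defeats an adversary who leaves $A_1,A_2$ unchanged.

The difficulty is an adversary who replaces the keys and authenticates strings of his choice. As in [DKO13, ADL14], we distinguish cases by how much entropy the tampered states retain. If one of them retains little, then it is a short leakage, and the message stays hidden even given the other state. If both retain a lot, they may determine the message, so we make the decoder reject.

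For this we store, under the pad, the value $\Psi(x_1,x_2)$ of a two-source condenser on the long parts $x_1,x_2$ of the states. If the tampered states were independent, their value of $\Psi$ would be unpredictable and the check would fail. But they are correlated through the message and through the honest check itself. The adversary might exploit the honest check to pass the new one.

Our main idea is to require a *certificate* for $\Psi$. This is a nonnegative function that is at least $1$ when the check passes, has small mean on independent sources, and is a combination of rectangles of small total weight. Both the sharing and the non-malleable extractor fool rectangles. Hence the certificate has nearly the same mean on real codewords as on independent states. The condenser itself needs no non-malleability, and the encoder never inverts an extractor.

We give two certified condensers, one for each term in $r$. The first uses the norm graphs of [KRS96]. The second uses Feige's lightest bin protocol [Fei99], which Li [Li13] brought to extractor constructions. It combines this with the sampling approach of [CZ16] and the iteration of a non-malleable extractor from [Li17, Section 8]. Low-error two-source condensers without certificates were constructed in [BCDT19].

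**Organization.** Section 2 collects the tools we cite. Section 3 constructs certified condensers, and Section 4 describes the sharing. Section 5 builds the code and proves Theorem 1.3. Section 6 lists open problems.

## 2 Preliminaries

Logarithms are to base 2, addition of strings is bitwise, and $\circ$ denotes concatenation. We write $U$ for an independent uniform string and $\approx_\varepsilon$ for statistical distance at most $\varepsilon$. Fields of characteristic two are constructed in deterministic polynomial time [Sho90].

### 2.1 Entropy and rectangles

We write $H_\infty(X)=-\log\max_x\Pr[X=x]$ and $\widetilde H_\infty(X\mid\Lambda)=-\log\mathbb E_\lambda\max_x\Pr[X=x\mid\Lambda=\lambda]$. If $\Lambda$ takes at most $2^\ell$ values, then $\widetilde H_\infty(X\mid\Lambda)\ge H_\infty(X)-\ell$ [DORS08].

A *box* is a product set, and a *rectangle* is a box with two factors. A function $P$ on a product of two sets has *weight at most $W$* if it is a finite sum $\sum_ic_i\mathbf 1_{Q_i}$ over rectangles $Q_i$ with $\sum_i|c_i|\le W$. In that case $|P|\le W$ everywhere. Weight bounds add under sums and multiply under products.

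### 2.2 Prerequisites from previous work

**Theorem 2.1 ([GUV09], with [DORS08] for the average case).** There is a constant $c_0$ such that for all $n,m$, $\varepsilon\le1/2$ and $d\ge c_0\log(n/\varepsilon)$, there is an explicit $\mathsf{Ext}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ with the following property. If $\widetilde H_\infty(X\mid\Lambda)\ge c_0(m+\log(1/\varepsilon))$ and $R$ is uniform and independent of $(X,\Lambda)$, then $(\mathsf{Ext}(X,R),R,\Lambda)\approx_\varepsilon(U,R,\Lambda)$.

**Theorem 2.2 ([KRS96]).** Let $N:\mathbb F_{q^t}\to\mathbb F_q$ be the norm. For distinct $v_1,\dots,v_t\in\mathbb F_{q^t}$ and any $\tau\in\mathbb F_q$, at most $t!$ elements $x$ satisfy $N(x+v_i)=\tau$ for all $i$.

**Theorem 2.3 ([Li23, Li17]).** There is a constant $0<\gamma<0.1$ such that for all large $a$ and all $\mu\le\gamma a$, there is an explicit $\mathsf{nmExt}:\{0,1\}^a\times\{0,1\}^a\to\{0,1\}^\mu$ with the following property. Let $(V,V')$ be independent of $(W,W')$, with $H_\infty(V),H_\infty(W)\ge0.9a$. Suppose that $V'\ne V$ always, or that $W'\ne W$ always. Then
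$$(\mathsf{nmExt}(V,W),\mathsf{nmExt}(V',W'),V,V')\approx_{2^{-\gamma a}}(U,\mathsf{nmExt}(V',W'),V,V').$$
The same holds with $W,W'$ as the last two entries.

Here [Li23] gives a two-source non-malleable extractor for min-entropy $0.8a$ with error $\varepsilon_0=2^{-\Omega(a)}$ and output length $\Omega(a)$. By [Li17, Section 8], its truncation to $\mu$ bits is strong for min-entropy $0.9a$, with error $2^{2\mu}(\varepsilon_0+2^{1-0.1a})$. Randomized tampering reduces to deterministic tampering by fixing its coins.

**Lemma 2.4.** Let $A=(A_1,A_2)$ be uniform, let $A'=(g_1(A_1),g_2(A_2))$ for arbitrary functions $g_1,g_2$, and let $Q$ be a rectangle. For every $\sigma$,
$$\left|\Pr[A\in Q,\ \mathsf{nmExt}(A)=\sigma]-2^{-\mu}\Pr[A\in Q]\right|\le2^{-\gamma a}.$$
If $A'\ne A$ throughout $Q$, then for every $c$ the same bound holds with the condition $\mathsf{nmExt}(A')=c$ added to both probabilities.

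*Proof.* If $Q=Q_1\times Q_2$ has density below $2^{-\gamma a}$, both claims are immediate. Otherwise the uniform distributions on $Q_1$ and $Q_2$ have min-entropy at least $0.9a$. If $A'\ne A$ throughout $Q$, then some $g_j$ has no fixed point in $Q_j$, and Theorem 2.3 gives the second claim. The first follows from Theorem 2.3 with any tampering that has no fixed points. ∎

## 3 Certified Condensers

Let $\Omega_n$ be the set of pairs $(X,x)$, where $X$ is a distribution on $\{0,1\}^n$ and $x\in\{0,1\}^n$. One may think of a party who holds a sample and knows its distribution.

**Definition 3.1.** A function $\Psi:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^\rho$ is a *$(\rho,\varepsilon)$-certified condenser* if for every $\tau\in\{0,1\}^\rho$ there is a function $P_\tau:\Omega_n\times\Omega_n\to[0,\infty)$ such that:

1. $P_\tau((X,x),(Y,y))\ge1$ whenever $\Psi(x,y)=\tau$;
2. $P_\tau$ has weight at most $2^\rho$;
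3. if $H_\infty(X),H_\infty(Y)\ge\rho$, then $\mathbb E\,P_\tau((X,x),(Y,y))\le\varepsilon$ for independent $x\sim X$ and $y\sim Y$.

Only $\Psi$ has to be efficiently computable. Shorter outputs may be padded with zeros, taking $P_\tau=0$ for values that never occur. In particular $\rho$ may always be increased. If $\rho>n$ then condition 3 is vacuous and a constant function works, so both constructions below assume $\rho\le n$. Throughout, $n\ge2$ and $\varepsilon\le1/2$.

### 3.1 A construction for very small error

Let $\rho=\lceil C_1n^{2/3}\log^{1/3}(n/\varepsilon)\rceil$ for a large constant $C_1$.

- Let $D=\lceil n/\lfloor\rho/2\rfloor\rceil$, $q=2^{\lfloor\rho/D\rfloor}$ and $t=\lceil n/\log q\rceil$. Then $D=O(n/\rho)$, $t=O(n^2/\rho^2)$ and $D,t\le n$.
- View strings of at most $n$ bits as elements of $\mathbb F_{q^t}$, by padding with zeros.

The construction has two steps.

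1. Cut $y$ into $D$ blocks $y^{(1)},\dots,y^{(D)}$ of at most $\rho/2$ bits.
2. Output $\Psi(x,y)=(N(x+y^{(1)}),\dots,N(x+y^{(D)}))$.

**Lemma 3.2.** This is an explicit $(\rho,\varepsilon)$-certified condenser.

*Proof.* Put $\vartheta=2^{-\rho/(2D)}$. Given $Y$, call a value $v$ of block $j$ *rare* if $\Pr[Y^{(j)}=v]<\vartheta$. For $\tau=(\tau_1,\dots,\tau_D)$ define
$$P_\tau=\mathbf 1[\text{no block of }y\text{ is rare}]+\sum_{j=1}^D\mathbf 1[y^{(j)}\text{ is rare}]\cdot\mathbf 1[N(x+y^{(j)})=\tau_j].$$
Condition 1 is clear. Splitting the $j$th summand by the value of $y^{(j)}$ shows that the weight is at most $1+D2^{\rho/2}\le2^\rho$.

Now let $X,Y$ have min-entropy at least $\rho$. At most $\vartheta^{-D}=2^{\rho/2}$ strings have no rare block, so the first term has mean at most $2^{-\rho/2}$.

Fix $j$, and let $\pi(x)$ be the probability that $Y^{(j)}$ is rare and $N(x+Y^{(j)})=\tau_j$. Draw $t$ independent copies of $Y^{(j)}$. With probability at least $\max(\pi(x)-t\vartheta,0)^t$, they are distinct and all satisfy this equation. By Theorem 2.2, any $t$ distinct values do so for at most $t!$ choices of $x$. Hence
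$$\mathbb E\max(\pi(X)-t\vartheta,0)^t\le t!\,2^{-\rho},$$
and Jensen's inequality gives $\mathbb E\,\pi(X)\le t\vartheta+t2^{-\rho/t}$. Altogether,
$$\mathbb EP_\tau\le2^{-\rho/2}+Dt\left(2^{-\rho/(2D)}+2^{-\rho/t}\right)\le3n^2\,2^{-\Omega(\rho^3/n^2)}\le\varepsilon$$
when $C_1$ is large. ∎

### 3.2 A construction for polylogarithmic entropy

We use the following ingredients.

- Let $t$ be the least even integer with $t\ge\log(4/\varepsilon)$. We may assume $t\le n$.
- Let $K$ be the power of two in $[1024t,2048t)$. Let $M=\mathrm{poly}(n)$ be a power of two with $M\ge\max(4K,n)$ and $\log M\ge c_0\log(32n)$. Put $p=K/M$ and $\eta=M^{-3t}$.
- Let $a=C_2t\log M$ for a large integer constant $C_2$. Put $a'=a-\log M$ and $\mu=\lfloor\gamma a\rfloor$. Let $\mathsf{nmExt}$ be given by Theorem 2.3. Its error is at most $\eta$.
- Let $\mathsf{Samp}:\{0,1\}^n\times[M]\to\{0,1\}^{a'}$ and $\mathsf{Ext}:\{0,1\}^n\times\{0,1\}^\mu\to\{0,1\}^{a'}$ be given by Theorem 2.1, with errors $1/32$ and $\eta$ respectively.

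We call each $i\in[M]$ a *row* and write it with $\log M$ bits. On input $(x,y)$:

1. For every row $i$, let $V_i^0=\mathsf{Samp}(x,i)$ and $W_i^0=\mathsf{Samp}(y,i)$.
2. For $h=0,\dots,t-1$, compute
$$R_i^h=\mathsf{nmExt}(V_i^h\circ i,\,W_i^h\circ i),\qquad V_i^{h+1}=\mathsf{Ext}(x,R_i^h),\qquad W_i^{h+1}=\mathsf{Ext}(y,R_i^h).$$
3. Place row $i$ in one of $M/K$ bins, given by the first $\log(M/K)$ bits of $V_i^t$.
4. Output the first least loaded bin $v$ and the set $S$ of rows in it.

Since $|S|\le K$, the output has $O(t\log n)$ bits.

**Lemma 3.3.** This is an explicit $(\rho,\varepsilon)$-certified condenser with $\rho=O(\log^3(1/\varepsilon)\log n)$.

*Proof.* Take $\rho=C_3t^2a$ for a large integer constant $C_3$. Call row $i$ *good for $(X,x)$* if $\Pr[\mathsf{Samp}(X,i)=\mathsf{Samp}(x,i)]\le32\cdot2^{-a'}$. Let $g_i$ indicate that $i$ is good for both $(X,x)$ and $(Y,y)$. For $\tau=(v,S)$ with $|S|\le K$, define
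$$\xi_i=g_i\cdot\big(\mathbf 1[\text{row }i\text{ is in bin }v]-p\big),\qquad P_\tau=\Big(\frac4K\sum_{i\notin S}\xi_i\Big)^t+\Big(\frac2M\sum_{i\in[M]}(1-g_i)\Big)^t.$$
Both terms are nonnegative because $t$ is even.

Suppose $\Psi(x,y)=\tau$. If at least $M/2$ rows have $g_i=0$, the second term is at least $1$. Otherwise at least $M/4$ rows outside $S$ have $g_i=1$. Each of them has $\xi_i=-p$, and the other rows outside $S$ contribute zero, so the first term is at least $1$. This proves condition 1.

The values $(V_i^h,W_i^h)_{h\le t}$ form the transcript of a two-party protocol. Each transcript, together with the condition $g_i=1$, defines a rectangle on which $\xi_i$ is a constant in $[-1,1]$. So $\xi_i$ has weight at most $2^{2(t+1)a}$, while $1-g_i$ has weight at most $2$. Thus $P_\tau$ has weight $2^{O(t^2a)}\le2^\rho$, which is condition 2.

For condition 3, let $X,Y$ be independent with min-entropy at least $\rho$. The next claim adapts an argument from [Li17, Section 8].

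**Claim 3.4.** Let $I$ be a set of at most $t$ rows, and let $G$ be the event that $g_i=1$ for all $i\in I$. If $\Pr[G]\ge\eta$, then conditioned on $G$ the bins of the rows in $I$ are $t4^{t+1}\eta$-close to independent and uniform.

*Proof of the claim.* We condition on $G$ throughout. It is a rectangle, so $X$ and $Y$ remain independent, and each loses at most $\log(1/\eta)$ bits of min-entropy. Fix $i\in I$. Since row $i$ is good, $V_i^0$ and $W_i^0$ have min-entropy at least $a'-5-\log(1/\eta)\ge0.9a$.

Order the rows of $I\setminus\{i\}$, and let $J_h$ consist of the first $h$ of them, or all of them if there are fewer. Let $\Pi_h$ consist of

- the pairs $(V_l^{h'},W_l^{h'})$ for $l\in I$ and $h'<h$, and
- the pairs $(V_l^h,W_l^h)$ for $l\in J_h$.

Given $\Pi_h$, the sources $X$ and $Y$ are independent. Moreover, for every $l\in I$, the string $V_l^h$ is then a function of $X$ and $W_l^h$ is a function of $Y$. For $h\ge1$ let $\delta_h$ be the distance between $(V_i^h,W_i^h,\Pi_h)$ and $(U,U,\Pi_h)$, and put $\delta_0=0$. We show that $\delta_{h+1}\le4\delta_h+4\eta$.

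Let $j$ be the row in $J_{h+1}\setminus J_h$. If there is none, omit $R_j^h$ in what follows. The appended indices make the inputs to $\mathsf{nmExt}$ in rows $i$ and $j$ different. Apply Theorem 2.3 for each value of $\Pi_h$. For $h=0$ it applies directly, and for $h\ge1$ we compare with uniform $(V_i^h,W_i^h)$ at an average cost of $2\delta_h$. Given $\Pi_h$, the pair $(R_i^h,R_j^h)$ depends on $X$ only through $(V_i^h,V_j^h)$. Therefore
$$(R_i^h,R_j^h,X,\Pi_h)\approx_{\eta+2\delta_h}(U,R_j^h,X,\Pi_h).$$

Now let
$$\Lambda=\big(\Pi_h,\ (V_l^h)_{l\in I},\ R_j^h,\ (V_l^{h+1})_{l\in J_{h+1}}\big).$$
This is a function of $(R_j^h,X,\Pi_h)$, so $R_i^h$ is $(\eta+2\delta_h)$-close to uniform given $\Lambda$. Each entry after $\Pi_h$ is a function of one source once the earlier entries are fixed. Hence, given $\Lambda$, the sources are independent and $R_i^h$ is a function of $Y$. Also $\Lambda$ has $O(t^2a)$ bits, so for large $C_3$ the source $X$ retains the entropy required by $\mathsf{Ext}$.

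By Theorem 2.1, $V_i^{h+1}$ is $(2\eta+2\delta_h)$-close to uniform given $(\Lambda,R_i^h)$, and hence given $(\Lambda,Y)$. The latter determines $\Pi_{h+1}$. By symmetry, $W_i^{h+1}$ is equally close to uniform given $\Pi_{h+1}$. The two strings are independent given $\Pi_{h+1}$, which proves the recurrence.

It follows that $\delta_t\le4^{t+1}\eta$. Since $\Pi_t$ determines the bins of all other rows in $I$, a hybrid argument over $i\in I$ proves the claim. ∎

Let $B$ be a Bernoulli variable of mean $p$. Every monomial of total degree $t$, with all exponents $e_i\ge1$, satisfies
$$\Big|\mathbb E\prod_{i\in I}\xi_i^{e_i}\Big|\le\prod_{i\in I}\big|\mathbb E(B-p)^{e_i}\big|+2t4^{t+1}\eta.$$
This follows from the claim if $\Pr[G]\ge\eta$, and is immediate otherwise. Over the at most $M^t$ terms in the expansion of $(\sum_{i\notin S}\xi_i)^t$, the additive errors sum to at most $1$.

The product on the right vanishes if some $e_i=1$, and is otherwise at most $p^{|I|}$. The terms with $j\le t/2$ distinct rows therefore contribute at most
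$$\binom Mj j^tp^j\le(eK)^jt^{t-j}\le(eKt)^{t/2}.$$
So the first term of $P_\tau$ has mean at most $t(16et/K)^{t/2}+(4/K)^t\le2\cdot2^{-t}$.

For the second term, the pairs $(i,z)$ with $\Pr[\mathsf{Samp}(X,i)=z]>32\cdot2^{-a'}$ have density at most $1/32$. Hence fewer than $2^{c_0(a+5)}$ strings $x$ have more than $M/16$ rows that are not good. Otherwise the uniform distribution on those strings would violate the guarantee of $\mathsf{Samp}$. The same holds for $Y$. The second term thus has mean at most $4^{-t}+2^t\cdot2^{c_0(a+5)+1-\rho}\le2\cdot2^{-t}$.

In total $\mathbb EP_\tau\le4\cdot2^{-t}\le\varepsilon$. ∎

## 4 Sharing the Message

We mask the message with small-bias noise from [AGHP92], a technique also used in [DS05]. Let $p$ be an integer, and let $n\ge N_1\ge\dots\ge N_s\ge2p$. A message is $m=(m_2,\dots,m_s)$ with $m_j\in\{0,1\}^{N_j-2p}$. The procedure $\mathsf{Share}(m)$ is as follows.

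1. Choose $w_1\in\{0,1\}^{N_1}$ uniformly.
2. For each $j\ge2$, choose fresh uniform $\alpha,\zeta\in\mathbb F_{2^p}$. Let $\nu_j$ be the first $N_j$ bits of $(\alpha,\zeta,\zeta\alpha,\zeta\alpha^2,\dots)$.
3. Set $w_j=w_1|_{N_j}+\nu_j+(0^{2p}\circ m_j)$, where $w_1|_{N_j}$ is the prefix of length $N_j$.

The first $2p$ bits of $w_j+w_1|_{N_j}$ are $(\alpha,\zeta)$. They determine $\nu_j$, so the message can be recovered efficiently.

**Lemma 4.1.** For every $m$ and every box $B=B_1\times\dots\times B_s$, the probability that $\mathsf{Share}(m)\in B$ is within $sn2^{-p}$ of the density of $B$.

*Proof.* A nonzero parity of $\nu_j$ has the form $\mathrm{Tr}(c\alpha+\zeta F(\alpha))$, where $\deg F\le n$ and $(c,F)\ne(0,0)$. Its bias is zero if $F=0$, and at most $\Pr[F(\alpha)=0]\le n2^{-p}$ otherwise. By Fourier expansion and Cauchy–Schwarz, all $[0,1]$-valued functions $\varphi,\psi$ satisfy
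$$|\mathbb E\,\varphi(w_1)\psi(w_j)-\mathbb E\varphi(U)\,\mathbb E\psi(U)|\le n2^{-p}.$$
Here we first average $\varphi$ over the coordinates of $w_1$ after the first $N_j$.

The shares $w_2,\dots,w_s$ are independent given $w_1$. Apply the inequality with $\psi=\mathbf 1_{B_s}$ and $\varphi(w_1)=\Pr[w_j\in B_j\text{ for all }j<s\mid w_1]$, and use induction on $s$. ∎

## 5 The Non-Malleable Code

### 5.1 The construction

Let $n=n_1\ge\dots\ge n_s$. Let $\Psi$ be an explicit $(\rho,\varepsilon)$-certified condenser on $n$-bit inputs, where $\rho\ge\log(n/\varepsilon)$ and $\rho$ exceeds a large constant. Define, in this order,
$$\ell=\tbinom s2\rho,\qquad d=\lceil2c_0\rho\rceil,\qquad\mu=\ell+2s\rho,\qquad\theta=2d+4\ell,$$
$$a=\lceil(\theta+2\mu+2\rho)/\gamma\rceil,\qquad b=d+\ell+a+\rho,\qquad\Delta=\theta+2a+b+3\rho,$$
$$L=\Delta+2+\ell+\lceil c_0(\ell+\rho)\rceil,\qquad p=s(\Delta+3)+\rho.$$
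All of these are $O_s(\rho)$. Assume for now that $n_s\ge L+b+2p$. We use the following ingredients.

- Let $\mathsf{Share}$ be as in Section 4, with $N_j=n_j-L-b$. Its error on boxes is at most $\beta:=2^{-s(\Delta+2)}$.
- Let $\mathsf{nmExt}:\{0,1\}^a\times\{0,1\}^a\to\{0,1\}^\mu$ be given by Theorem 2.3.
- Let $\mathsf{Ext}:\{0,1\}^L\times\{0,1\}^d\to\{0,1\}^\ell$ be given by Theorem 2.1, with error $2^{-\rho}$.
- For $\kappa\in\mathbb F_{2^\rho}$ and a string $z$ cut into field elements $z_1,z_2,\dots$, let $\mathsf H_\kappa(z)=\sum_{i\ge1}z_i\kappa^i$.

The states have the form
$$Z_j=(w_j,u_j,y_j,e_j,A_j,\mathsf{tag}_j)\quad(j=1,2),\qquad Z_j=(w_j,u_j,\mathsf{tag}_j)\quad(j\ge3).$$
For $j\le2$ the fields have lengths $N_j,L,d,\ell,a,\rho$. For $j\ge3$ they have lengths $N_j,L+b-\rho,\rho$.

The *bulk* of state $j$ is $x_j=(w_j,u_j)$, padded with zeros to $n$ bits. At most $b$ bits of a state lie outside its bulk. Let $M_j$ denote state $j$ without its tag and, for $j\le2$, without $A_j$. Write
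$$\Psi^*(x)=(\Psi(x_i,x_j))_{i<j},\qquad\mathsf{nmExt}(A_1,A_2)=(\pi,\kappa_1,\omega_1,\dots,\kappa_s,\omega_s),$$
where $\pi$ has $\ell$ bits and $\kappa_j,\omega_j\in\mathbb F_{2^\rho}$. A word is *valid* if
$$e_1+e_2=\Psi^*(x)+\pi+\mathsf{Ext}(u_1,y_2)+\mathsf{Ext}(u_2,y_1),\tag{1}$$
$$\mathsf{tag}_j=\mathsf H_{\kappa_j}(M_j)+\omega_j\quad\text{for all }j.\tag{2}$$

To encode $m$:

1. Sample $(w_1,\dots,w_s)$ from $\mathsf{Share}(m)$.
2. Choose all $u_j$ and $y_1,y_2,e_1,A_1,A_2$ independently and uniformly.
3. Compute $e_2$ from (1), and then the tags from (2).

The decoder outputs $\bot$ on an invalid word. On a valid word it recovers the message from $(w_1,\dots,w_s)$.

**Theorem 5.1.** This is an explicit super-strongly non-malleable code with error $8s^2\varepsilon$ and message length $\sum_{j\ge2}(n_j-L-b-2p)$.

We prove this in the next three subsections.

### 5.2 One state and short leakage hide the message

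**Lemma 5.2.** Fix $i\in[s]$, and for each $j\ne i$ let $\lambda_j$ be a function of state $j$ with at most $2^{\Delta+2}$ values. For any two messages, the distributions of
$$\mathsf{View}_i=(Z_i,(\lambda_j(Z_j))_{j\ne i})$$
are $4\varepsilon$-close.

*Proof.* Suppose $i\ne1$. The case $i=1$ is the same with states 1 and 2 exchanged, since the encoder could equally choose $e_2$ uniformly and solve for $e_1$.

Fix all random choices of the encoder except $u_1$ and $y_2$. Then the keys and the states $Z_j$ for $j\ge3$ are fixed, and $Z_1$ is a function of $u_1$. So is $\Lambda=(\lambda_1(Z_1),\Psi^*(x))$, which takes at most $2^{\Delta+2+\ell}$ values. By the choice of $L$ and Theorem 2.1,
$$(\mathsf{Ext}(u_1,y_2),y_2,\Lambda)\approx_{2^{-\rho}}(U,y_2,\Lambda).$$
The left side determines $Z_2$ and $\lambda_1(Z_1)$, and hence the view. Thus the view changes by at most $2^{-\rho}$ if we choose $e_2$ uniformly and independently, while still computing the tags from (2).

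In this modified experiment, fix all fields other than the shares $w_j$ and the tags. These fields are uniform and independent of the shares, and each $Z_j$ becomes a function of $w_j$. Splitting by the values of the $\lambda_j$, any event concerning the view is a disjoint union of at most $2^{(s-1)(\Delta+2)}$ boxes in $(w_1,\dots,w_s)$. By Lemma 4.1, replacing the shares with independent uniform strings changes its probability by at most $2^{(s-1)(\Delta+2)}\beta\le2^{-\rho}$.

So for every message, the view is within $2\cdot2^{-\rho}\le2\varepsilon$ of one fixed distribution. ∎

### 5.3 Tampering that keeps entropy in two states is detected

Fix a split-state function $f$. Primes denote quantities computed from $Z'=f(Z)$. Call a string $z$ *heavy for state $j$* if $\Pr[f_j(U)=z]\ge2^{-\Delta}$. There are at most $2^\Delta$ such strings. We say that state $j$ is *light* when $Z_j'$ is not heavy for it.

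**Lemma 5.3.** For every message, the probability that $Z'\ne Z$, $Z'$ is valid, and at least two states are light is at most $3s^2\varepsilon$.

*Proof.* We compare three distributions of $Z$:

- $\mathcal R$ is the real distribution $\mathsf{Enc}(m)$.
- $\mathcal I$ takes the shares from $\mathsf{Share}(m)$ and makes all other fields independent and uniform.
- $\mathcal U$ is uniform.

Once all fields except $e_2$ and the tags are fixed, exactly one of the $2^{\ell+s\rho}$ completions is valid. Hence $\Pr_{\mathcal R}[F]=2^{\ell+s\rho}\Pr_{\mathcal I}[F\text{ and }Z\text{ is valid}]$ for every event $F$.

Write $A=(A_1,A_2)$, and let $\Gamma$ denote all the other fields. Under $\mathcal I$, the pair $A$ is uniform and independent of $\Gamma$. For fixed $\Gamma$, equations (1) and (2) say that $\mathsf{nmExt}(A)$ lies in a set $\Sigma_\Gamma$. This set has exactly one element for each value of $(\kappa_1,\dots,\kappa_s)$, so $|\Sigma_\Gamma|=2^{s\rho}$. Therefore
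$$\Pr_{\mathcal R}[F]=\mathbb E_{\Gamma\sim\mathcal I}\ \mathbb E_{\sigma\in\Sigma_\Gamma}\ 2^\mu\Pr_A[F\text{ and }\mathsf{nmExt}(A)=\sigma].\tag{3}$$

**Claim 5.4.** $\Pr_{\mathcal R}[A'=A,\ Z'\ne Z,\ Z'\text{ is valid}]\le2s\varepsilon$.

*Proof of the claim.* In this event both words satisfy (2) with the same keys. So for some $j$,
$$M_j'\ne M_j\quad\text{and}\quad\mathsf{tag}_j'+\mathsf{tag}_j=\mathsf H_{\kappa_j}(M_j')+\mathsf H_{\kappa_j}(M_j).\tag{4}$$
Fix $j$ and $\Gamma$. For $\sigma\in\Sigma_\Gamma$, let $Q_\sigma$ be the set of $A$ satisfying (4) when $\kappa_j$ is read from $\sigma$. This is a rectangle, because $Z_j'$ depends on at most one of $A_1,A_2$.

For fixed $A$ with $M_j'\ne M_j$, condition (4) is a nontrivial polynomial equation in $\kappa_j$ of degree at most $n$. Thus each $A$ lies in $Q_\sigma$ for at most an $n2^{-\rho}$ fraction of $\sigma\in\Sigma_\Gamma$. By (3) and Lemma 2.4, condition (4) has probability at most $n2^{-\rho}+2^{\mu-\gamma a}\le2\varepsilon$. Sum over $j$. ∎

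**Claim 5.5.** Let $B$ be a box of words on which $A'\ne A$, and let $c\in\{0,1\}^\mu$. The event $F=\{Z\in B,\ \mathsf{nmExt}(A')=c\}$ satisfies
$$\left|\Pr_{\mathcal R}[F]-\Pr_{\mathcal U}[F]\right|\le2^{\mu-\gamma a}+2^{2a}\beta.$$

*Proof of the claim.* For fixed $\Gamma$, the box is a rectangle in $A$, and $A_j'$ is a function of $A_j$. By (3) and Lemma 2.4, $|\Pr_{\mathcal R}[F]-\Pr_{\mathcal I}[F]|\le2^{\mu-\gamma a}$.

Splitting by the value of $A'$ writes $F$ as a disjoint union of at most $2^{2a}$ boxes. Fix the fields other than the shares and apply Lemma 4.1 to each box. This gives $|\Pr_{\mathcal I}[F]-\Pr_{\mathcal U}[F]|\le2^{2a}\beta$. ∎

**Claim 5.6.** For all $i<j$, $\Pr_{\mathcal R}[A'\ne A,\ \text{states }i,j\text{ are light},\ Z'\text{ is valid}]\le5\varepsilon$.

*Proof of the claim.* Consider the $\theta$-bit string
$$T=\big(y_1',\,y_2',\,e_1',\,e_2',\,\mathsf{Ext}(u_1',y_2'),\,\mathsf{Ext}(u_2',y_1')\big).$$
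Each value of $T$ defines a box, since $T$ contains both seeds. If $Z'$ is valid, then (1) gives $\Psi(x_i',x_j')=\tau$, where $\tau$ is a function of $T$ and $\mathsf{nmExt}(A')$ alone.

Partition the set of words for which states $i$ and $j$ are light according to the value of $(T,A_1',A_2')$. This gives at most $2^{\theta+2a}$ *cells*, each a box $C_1\times\dots\times C_s$. Here $C_l$ is defined by the conditions that fall on state $l$. For $l\le2$ it depends only on $(T,A_l')$, and for $l\ge3$ it is the same in every cell.

For a word in a given cell, let $X_l$ be the distribution of the bulk of $f_l(z)$ for $z$ uniform in $C_l$. Once the value of $T$ is fixed, the pair $(X_l,x_l')\in\Omega_n$ is a function of $Z_l$ alone. Define
$$\Phi(Z)=\mathbf 1[A'\ne A]\cdot P_\tau\big((X_i,x_i'),(X_j,x_j')\big)$$
on the cells, and $\Phi=0$ elsewhere. Then $\Phi\ge0$, and $\Phi\ge1$ on the event in the claim. It suffices to bound $\mathbb E_{\mathcal R}\Phi$.

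We first pass from $\mathcal R$ to $\mathcal U$. Fix the values of $T$ and $\mathsf{nmExt}(A')$, which fixes $\tau$. Each rectangle in the expansion of $P_\tau$ then pulls back to a box of words. Lightness of states $i$ and $j$ is a box condition. The event $A'\ne A$ is the disjoint union of the boxes $\{A_1'\ne A_1\}$ and $\{A_1'=A_1,\ A_2'\ne A_2\}$.

So $\Phi$ is a linear combination of indicators of events as in Claim 5.5, and the absolute values of the coefficients sum to at most $2^{\theta+\mu+\rho+1}$. By the choice of $a$ and $\Delta$,
$$|\mathbb E_{\mathcal R}\Phi-\mathbb E_{\mathcal U}\Phi|\le2^{\theta+\mu+\rho+1}\left(2^{\mu-\gamma a}+2^{2a}\beta\right)\le3\cdot2^{-\rho}.$$

It remains to bound $\mathbb E_{\mathcal U}\Phi$. Call a cell *small* if $C_i$ or $C_j$ has density below $2^{b+\rho-\Delta}$. The small cells have total measure at most $2^{\theta+2a+b+\rho-\Delta}=2^{-2\rho}$. Since $\Phi\le2^\rho$, they contribute at most $2^{-\rho}$.

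Condition $\mathcal U$ on any other cell. Then $\tau$ is constant, and $x_i',x_j'$ are independent samples from $X_i,X_j$. A given bulk extends to at most $2^b$ states, and a string that is not heavy has probability below $2^{-\Delta}$ under $f_i(U)$. Hence every value of $X_i$ has probability at most $2^{b-\Delta}/2^{b+\rho-\Delta}=2^{-\rho}$, and likewise for $X_j$. By Definition 3.1, the mean of $\Phi$ on this cell is at most $\varepsilon$.

Altogether $\mathbb E_{\mathcal R}\Phi\le\varepsilon+4\cdot2^{-\rho}\le5\varepsilon$. ∎

Claims 5.4 and 5.6 bound the probability in the lemma by $2s\varepsilon+5\binom s2\varepsilon\le3s^2\varepsilon$. ∎

### 5.4 Proofs of the main theorems

*Proof of Theorem 5.1.* Correctness, efficiency and the message length follow from the construction. Fix $f$. Let $O(m)$ equal $\mathsf{Tamper}_f(m)$, except that $O(m)=\bot$ whenever $Z'\ne Z$ and at least two states are light. By Lemma 5.3, $O(m)\approx_{3s^2\varepsilon}\mathsf{Tamper}_f(m)$.

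Let $\lambda_j(Z_j)$ record whether $Z_j'=Z_j$, together with the value $Z_j'$ if it is heavy and a special symbol otherwise. It takes at most $2(2^\Delta+1)\le2^{\Delta+2}$ values. Let $i^*$ be the index of the light state if there is exactly one, and let $i^*=1$ otherwise.

For each $i$, the variable $\mathsf{View}_i$ determines whether $i^*=i$. When $i^*=i$, it also determines $O(m)$. Indeed, it always shows whether $Z'=Z$, which settles the case of two or more light states. In the remaining cases all states other than $i$ are heavy, so it determines the whole of $Z'$.

Summing Lemma 5.2 over $i$ gives $O(m)\approx_{4s\varepsilon}O(\tilde m)$ for all $m,\tilde m$. The total error is at most $6s^2\varepsilon+4s\varepsilon\le8s^2\varepsilon$. ∎

*Proof of Theorem 1.3.* We may assume $r<n$, since otherwise no $k$ qualifies when $C\ge s$. Then $\log(n/\varepsilon)=O(r)$. Put $\varepsilon'=\varepsilon/(8s^2)$. Lemma 3.2 or Lemma 3.3 gives an explicit $(\rho,\varepsilon')$-certified condenser with $\log(n/\varepsilon')\le\rho=O_s(r)$.

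Any state shorter than $L+b+2p=O_s(r)$ is filled with zeros, and the decoder rejects if it is nonzero. Tampering with such a state either does nothing or always causes rejection, so security is unaffected. If fewer than two states remain, then no $k$ qualifies when $C$ is large.

Otherwise apply Theorem 5.1 to the remaining states, noting that its parameters only decrease with the number of states. The error is at most $\varepsilon$, and the message length is at least $n_2+\dots+n_s-O_s(r)$. Shorter messages are padded before encoding and truncated after decoding. ∎

Corollary 1.4 follows by taking $n_1=\dots=n_s=n$. Item 1 uses the second term in $r$, and items 2 and 3 use the first.

## 6 Conclusions and Open Problems

Explicit non-malleable codes achieve the capacity of the split-state model for every constant number of states, with exponentially small error at any fixed gap to capacity.

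What remains open is the optimal lower-order term. The probabilistic construction loses $O(\log(n/\varepsilon))$ message bits, which we match for constant error but not in general. Theorem 5.1 loses only a constant factor over the parameter of the condenser. An explicit $(O(\log(n/\varepsilon)),\varepsilon)$-certified condenser would therefore close the gap for all errors. It would also be interesting to know whether this approach extends to adversaries who share entanglement, where arguments based on rectangles do not directly apply.
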